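# The Optimal Time–Space Trade-off for Succinct Range Minimum Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the cell-probe complexity of succinct range minimum queries (RMQ). For word size $w\ge\log n$ and $1\le r\le n$ bits of redundancy, the optimal query time is
$$\Theta\left(1+\frac{\log(n/r)}{\log w}\right).$$
Both bounds are new. The lower bound, $r\ge n/w^{O(t)}$ for query time $t$, improves Liu's bound $r\ge n/w^{O(t\log^2t)}$. It also holds for bounded-error query algorithms. The upper bound shows that one redundant bit suffices for $O(\log n/\log\log n)$ probes, where $O(\log n)$ was known.

## 1. Introduction

Let $A[1..n]$ be an array of distinct integers. An RMQ data structure returns $\mathrm{RMQ}(i,j)=\arg\min_{i\le k\le j}A[k]$ without access to $A$. The number of possible answer tables is the Catalan number $C_n$, and $\log C_n=2n-1.5\log n+O(1)$. A structure has *redundancy* $r$ if it uses at most $\lceil\log C_n\rceil+r$ bits.

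We work in the cell-probe model. Memory consists of $w$-bit cells, and query time is the worst-case number of cells read. We assume $w\ge\log n$. Grouping a constant number of cells extends the asymptotic bounds to $w=\Omega(\log n)$. Logarithms and entropies are in base two.

### Previous results

Fischer and Heun [FH11] achieved $2n+o(n)$ bits and constant time. The best known trade-off comes from Navarro and Sadakane [NS14], building on Pătraşcu [Pat08]; see [LY20] for non-constant $t$. For $w=\Theta(\log n)$, it gives time $O(t)$ and redundancy $n/(\frac{\log n}{t})^{\Omega(t)}$, apart from lookup tables.

Liu and Yu [LY20] proved the first lower bound, $r\ge n/w^{O(t^2\log^2t)}$. Liu [Liu21] improved it to $r\ge n/w^{O(t\log^2t)}$. For constant redundancy and $w=\Theta(\log n)$, the optimal time was known to lie between $\Omega(\log n/(\log\log n)^3)$ and $O(\log n)$.

For the rank problem, matching bounds are due to Pătraşcu and Viola [PV10] and Yu [Yu19].

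### New results

**Theorem 1.** Let $n$ be sufficiently large, $w\ge\log n$ and $1\le r\le n$. Every RMQ data structure with redundancy $r$ and query time $t$ satisfies
$$r\ \ge\ n/w^{128t+18}.$$
This holds even if the query algorithm tosses private coins and errs with probability at most $1/3$ on each input and query.

**Theorem 2.** For $n\ge4$, $w\ge\log n$ and $1\le r\le n$, there is a deterministic RMQ data structure with redundancy $r$ and query time $O(1+\log(n/r)/\log w)$.

The two theorems determine the query time up to a constant factor for all $1\le r\le n$. For example, if $w=\Theta(\log n)$ and $1\le r\le n^{0.99}$, the optimal time is $\Theta(\log n/\log\log n)$. Theorem 2 is a cell-probe result, and we do not claim a word-RAM implementation.

### Ideas and their sources

**Lower bound.** As in [PV10], we publish growing sets of cells and show that a hard query reads a newly published cell in a constant fraction of the rounds. From [LY20] we take the hard queries, which sit at running minima, and the idea of revealing which intervals contain them.

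The losses in [LY20, Liu21] come from analysing adaptive probes one layer at a time. We instead resample all the cells read by the public queries at once, in the spirit of the decision-tree hybrids of [OSSS05]. The result is almost independent of the public answers, but it need not encode any input. We use Talagrand's convex distance inequality to repair it to a valid memory state. Outside a small set of cells, which we also publish, the repair is unlikely to change any given cell. This yields Lemma 3, which is not specific to RMQ.

**Upper bound.** We use the spillover representation of [Pat08] in a tree of degree $w^{\Omega(1)}$. Following Yu [Yu19], we combine the children of a node by an approximate nonnegative tensor decomposition. For RMQ we must also expose the relative order of the children's minima, which is not a smooth function of their values. We handle this with a dyadic decomposition on whose boxes the order is constant. Configurations with many near-ties need too many boxes, so we encode them separately and let the near-ties pay for the overhead.

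## 2. Preliminaries

### Depth sequences

Scan $A$ from left to right with a stack. At step $j$, pop all entries larger than $A[j]$ and push $A[j]$. Let $D_j$ be the resulting stack size. Then $D_j=|\{i\le j:\mathrm{RMQ}(i,j)=i\}|$, so the answers determine $D$. Conversely,
$$\mathrm{RMQ}(i,j)\text{ is the rightmost position of the minimum of }D_i,\dots,D_j. \tag{1}$$
To see this, let $m=\mathrm{RMQ}(i,j)$. Entry $m$ stays on the stack through step $j$, so $D_k>D_m$ for $m<k\le j$. The entries below it come from positions before $i$, so $D_k\ge D_m$ for $i\le k\le m$.

The possible sequences form the set
$$\mathcal D_n=\{D\in\mathbb Z^n: D_1=1,\ 1\le D_{i+1}\le D_i+1\}.$$
Indeed, each such sequence arises from $A[i]=nD_i-i$.

Put $D_0=0$. For each $i$, write $D_{i-1}+1-D_i$ down-steps followed by one up-step, and finish with $D_n$ down-steps. This is a bijection from $\mathcal D_n$ to the Dyck paths of length $2n$. Hence $|\mathcal D_n|=C_n$, which is at least $4^n/n^2$ for large $n$. We regard $D$ as the input, fixing one array for each $D$.

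### Two standard inequalities

The variational formula for relative entropy, together with $\ln2<1$, gives for distributions $\alpha,\beta$ and any real function $g$
$$\mathbb E_\alpha g\le \mathrm{KL}(\alpha\|\beta)+\ln\mathbb E_\beta e^{g}. \tag{2}$$

Let $\Omega$ be a finite product set and let $V\subseteq\Omega$ be nonempty. The convex distance from $y\in\Omega$ to $V$ is defined by
$$\operatorname{dist}(y,V)^2=\min_\nu\sum_c\Pr_{z\sim\nu}[z_c\ne y_c]^2,$$
where $\nu$ ranges over distributions on $V$ and $c$ over coordinates. Talagrand's inequality [Tal95, Theorem 4.1.1] states that, for uniform $y\in\Omega$,
$$\mathbb E\exp\big(\operatorname{dist}(y,V)^2/4\big)\le|\Omega|/|V|. \tag{3}$$

## 3. A decoupling lemma

Let $\Sigma=\{0,1\}^w$. A *decision tree* is a deterministic algorithm that adaptively probes a memory state in $\Sigma^s$ and returns an output.

**Lemma 3.** Let $s\le2^w$, $t\ge1$ and $V\subseteq\Sigma^s$. Let $Z$ be a random element of $V$, and let $P\subseteq[s]$ be a random set, arbitrarily correlated with $Z$. Let $\Phi$ be a decision tree that makes at most $q$ probes on $Z$ in expectation. Put
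$$a=sw-H(Z)+3w\,\mathbb E|P|+1.$$
Using additional randomness, one can define a set $P'\supseteq P$ and a state $Z'\in V$ with the following properties.

* **(a)** $\mathbb E|P'|\le\mathbb E|P|+q+512t^2a$.
* **(b)** $I(\Phi(Z):Z')\le2a$.
* **(c)** Let $T$ be any decision tree of depth at most $t$. Condition on any value of $(Z,P,P')$ for which $T$, run on $Z$, probes no cell of $P'\setminus P$. Then $T(Z')\neq T(Z)$ with probability at most $1/8$.

*Proof.* Let $\Pi$ consist of $P$ and the contents of $Z$ on $P$. Listing address–content pairs with continuation bits shows that $H(\Pi)\le3w\mathbb E|P|+1\le a$.

For a value $\pi$ of $\Pi$, let $\Omega_\pi$ be the product set of all states having the contents specified by $\pi$. Put $V_\pi=V\cap\Omega_\pi$ and $\delta_\pi=sw-H(Z\mid\Pi=\pi)$. Then
$$\mathbb E\delta_\Pi\le sw-H(Z)+H(\Pi)\le a.$$

*Resampling.* Let $R$ be the set of cells outside $P$ that $\Phi$ probes on $Z$. Let $F$ list their contents in order of first probe. Obtain $Y$ from $Z$ by replacing the cells of $R$ with fresh uniform words.

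Condition on $\Pi=\pi$. By simulating $\Phi$, the string $F$ determines $R$, the contents $Z|_R$, and $\Phi(Z)$. The possible values of $F$ form a prefix-free set, so $H(F\mid\pi)\le w\mathbb E[|R|\mid\pi]$. The pairs $(F,Y)$ and $(Z,Y|_R)$ determine each other, so
$$H(F,Y\mid\pi)=H(Z\mid\pi)+w\mathbb E[|R|\mid\pi].$$
Subtracting gives $H(Y\mid F,\pi)\ge sw-\delta_\pi$. Since $H(Y\mid\pi)\le sw$, we obtain
$$I(F:Y\mid\pi)\le\delta_\pi,\qquad H(Y\mid\pi)\ge sw-\delta_\pi. \tag{4}$$

*Repair.* Given $\pi$, the state $Y$ lies in $\Omega_\pi$. By (4), its relative entropy from the uniform distribution on $\Omega_\pi$ is at most $\delta_\pi$. Also $\log|V_\pi|\ge H(Z\mid\pi)$, so $|\Omega_\pi|/|V_\pi|\le2^{\delta_\pi}$. Inequalities (2) and (3) now give
$$\mathbb E[\operatorname{dist}(Y,V_\pi)^2\mid\pi]\le8\delta_\pi.$$

For each $(\pi,y)$, fix a distribution $\nu_{\pi,y}$ on $V_\pi$ attaining $\operatorname{dist}(y,V_\pi)$. Draw $Z'$ from $\nu_{\Pi,Y}$ with fresh randomness. Define
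$$G=\Big\{c:\Pr_{z\sim\nu_{\Pi,Y}}[z_c\ne Y_c]>\frac1{8t}\Big\},\qquad P'=P\cup R\cup G.$$
We have $|G|\le64t^2\operatorname{dist}(Y,V_\Pi)^2$, which proves (a).

The state $Z'$ is generated from $(\Pi,Y)$, and $\Phi(Z)$ is a function of $(\Pi,F)$. Hence
$$I(\Phi(Z):Z')\le I(\Phi(Z):\Pi,Y)\le H(\Pi)+I(F:Y\mid\Pi)\le2a,$$
which proves (b).

For (c), condition also on $Y$. Each cell $c$ that $T$ probes on $Z$ lies in $P$ or outside $P'$. In the first case $Z'_c=Z_c$. In the second case $Y_c=Z_c$ and $c\notin G$, so $Z'_c\ne Z_c$ with probability at most $1/(8t)$. Thus, with probability at least $7/8$, the two states agree on all these cells, and $T$ has the same execution on both. ∎

## 4. The lower bound

Throughout this section $n$, and hence $w$, is sufficiently large. Clearly $t\ge1$. We may assume $t\le w$, since otherwise Theorem 1 is trivial. Set
$$d=r+100w\le rw^2,\qquad \Lambda=w^8.$$
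If $d\Lambda^2>n$, the theorem is immediate. Otherwise let $J\ge1$ be the largest integer with $d\Lambda^{2J}\le n$. We will prove
$$t\ge J/8. \tag{5}$$
This gives $n<d\Lambda^{2J+2}\le rw^{128t+18}$, as required.

Put $B=\Lambda^{2J}$, and split the first $dB$ positions into $d$ *blocks* of length $B$. For a position $x$ in a block, let $\hat x$ be the last position of that block. Call $x$ a *record* if $D_x<D_y$ for all $x<y\le\hat x$. By (1), this is equivalent to $\mathrm{RMQ}(x,\hat x)=x$. Let $S(D)$ be the set of records.

For $1\le j\le J$, split each block into *level-$j$ intervals* of length $L_j=\Lambda^{2(J-j)}$. Let $\mathcal E_j(D)$ be the set of level-$j$ intervals that contain a record. Put $N_j=d\Lambda^j$ for $0\le j\le J$, so that $N_j\sqrt{L_j}=d\sqrt B$.

### 4.1 Records of a random walk

Let $\mu$ be the law of the unconstrained walk $D_1=1$, $D_{i+1}=D_i+1-g_i$. Here the $g_i$ are independent, with $\Pr[g_i=k]=2^{-k-1}$ for $k\ge0$. Every $D\in\mathcal D_n$ has
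$$\mu(D)=2^{-2n+1+D_n}\ge4^{-n}\ge\frac1{n^2C_n}. \tag{6}$$
The definitions of $S$ and $\mathcal E_j$ make sense for all walks. Under $\mu$, the records of different blocks are independent.

Read a block backwards from its last position. The walk then has independent steps $g_i-1\ge-1$, and the records occur at its strict running minima. The offsets $\hat x-x$ of the records therefore form a renewal process started at $0$ and restricted to $[0,B)$. Its gap $\tau$ is the first passage time of the walk to $-1$.

Conditioning on the first step shows that $\phi(z)=\mathbb Ez^\tau$ satisfies $\phi=z/(2-\phi)$. Hence $\phi(z)=1-\sqrt{1-z}$. Both $1/(1-\phi)$ and $(1-\phi)/(1-z)$ equal $(1-z)^{-1/2}$, so
$$\Pr[k\text{ is a renewal time}]=\Pr[\tau>k]=u_k:=\binom{2k}k4^{-k}.$$
We use the standard estimates $u_k\le1/\sqrt{k+1}$ and, for $L\ge1$,
$$u_L\ge\frac1{2\sqrt L},\qquad \sum_{k<L}u_k=2Lu_L\ge\sqrt L.$$

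**Lemma 4.** For every fixed set $\mathcal T$ of level-$j$ intervals and every $\theta>0$,
$$\mathbb E_\mu(1+\theta)^{|\mathcal E_j\cap\mathcal T|}\le2^d\exp(120\theta^2|\mathcal T|).$$

*Proof.* Write $L=L_j$. Given a renewal in $[x,x+L)$, the expected number of renewals in $[x,x+2L)$ is at least $\sum_{k<L}u_k\ge\sqrt L$. Unconditionally, this expectation is at most $2L/\sqrt{x+1}$. So $[x,x+L)$ contains a renewal with probability at most $2\sqrt{L/(x+1)}$.

Number the intervals of one block $1,2,\dots$ in order of increasing offset. Starting from any renewal in interval $i$, the process visits interval $i+g$ with probability at most $\min(1,2/\sqrt{g-1})\le3/\sqrt g$. The same bound holds for visiting interval $g$ from offset $0$.

Suppose the block contains $m$ intervals of $\mathcal T$, of which $X$ are visited. By the renewal property, the intervals of ranks $i_1<\dots<i_k$ among these $m$ are all visited with probability at most $\prod_{l=1}^k3/\sqrt{i_l-i_{l-1}}$, where $i_0=0$. Expanding $(1+\theta)^X$ over subsets gives, for any $\beta>0$,
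$$\mathbb E(1+\theta)^X\le\sum_{k\ge0}\ \sum_{\substack{g_1,\dots,g_k\ge1\\ g_1+\dots+g_k\le m}}\ \prod_{l=1}^k\frac{3\theta}{\sqrt{g_l}}
\le e^{\beta m}\sum_{k\ge0}\Big(3\theta\sum_{g\ge1}\frac{e^{-\beta g}}{\sqrt g}\Big)^k.$$
The innermost sum is at most $\sqrt{\pi/\beta}$. Taking $\beta=36\pi\theta^2$ bounds the right side by $2e^{120\theta^2m}$. Multiplying over the $d$ independent blocks finishes the proof. ∎

Call $D$ *typical* if it satisfies the following three conditions.

* **(T1)** $|S(D)|\ge d\sqrt B/16$.
* **(T2)** For every $j$, each level-$j$ interval contains at most $10w\sqrt{L_j}$ records.
* **(T3)** For every $j$, $|\mathcal E_j(D)|\le250N_j$.

**Lemma 5.** At least $3/4$ of the sequences in $\mathcal D_n$ are typical.

*Proof.* We first bound the failure probabilities under $\mu$.

For (T1), let $k=\lfloor\sqrt B/4\rfloor$. Since $\phi(e^{-1/B})\ge1-B^{-1/2}$, independent gaps satisfy
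$$\mathbb E\big[1-e^{-(\tau_1+\dots+\tau_k)/B}\big]\le k/\sqrt B\le1/4.$$
By Markov's inequality, $\Pr[\tau_1+\dots+\tau_k\ge B]\le\frac1{4(1-1/e)}<\frac12$. So each block has at least $\sqrt B/4$ records with probability at least $1/2$. By Hoeffding's inequality, at least $d/4$ blocks do, except with probability $e^{-d/8}$.

For (T2), consider an interval of length $L$ with more than $k=10w\sqrt L$ records. The $k$ gaps following its first renewal must all be at most $L$. This has probability at most $(1-u_L)^k\le e^{-5w}$. There are at most $2n$ intervals over all levels.

For (T3), apply Lemma 4 to all $d\Lambda^{2j}$ level-$j$ intervals, with $\theta=\Lambda^{-j}$. Since $\ln(1+\theta)\ge\theta/2$, Markov's inequality gives $\Pr[|\mathcal E_j|>250N_j]\le e^{121d-125d}$.

The total failure probability under $\mu$ is at most $e^{-d/8}+2ne^{-5w}+Je^{-4d}\le n^{-3}$. By (6), at most a $1/n$ fraction of $\mathcal D_n$ is atypical. ∎

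### 4.2 Proof of Theorem 1

**The input distribution.** There are at most $n$ queries of the form $(x,\hat x)$. Repeating each one $O(w)$ times and taking the majority reduces its error to $1/(4n)$. Fix the coins of these amplified algorithms so that all of them are correct on at least $3/4$ of $\mathcal D_n$. Let $\mathcal G$ be the set of typical inputs on which all of them are correct. Then $|\mathcal G|\ge C_n/2$.

Let $D$ be uniform on $\mathcal G$. Let $Z\in\Sigma^s$ be its memory state, padded to whole cells, and let $V$ be the set of states of inputs in $\mathcal G$. A state determines the majority answer to every query, so distinct inputs have distinct states. Hence
$$sw-H(Z)+1\le r+w+2\le d.$$
Also $s\le n\le2^w$.

**The public procedures.** The query $\mathrm{RMQ}(x,\hat x)$ returns the first record at or after $x$. We can therefore compute $\mathcal E_j(D)$ block by block. Start at the first position of the block, find the next record, output its interval, and continue from the position after that interval.

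This takes $|\mathcal E_j(D)|$ queries. With the amplified algorithms, we obtain a decision tree $\Phi_j$ that outputs $\mathcal E_j$ on every state of $V$. By (T3), it makes $O(wtN_j)=O(w^2N_j)$ probes there.

**Publishing.** Let $P_0=\emptyset$. For $j=1,\dots,J$, apply Lemma 3 to $Z$, $P_{j-1}$ and $\Phi_j$. Call the resulting set $P_j$, the resulting state $Z^{(j)}$, and the lemma's parameter $a_j$.

We claim that $\mathbb E|P_j|\le w^3N_j$. If this holds for $j-1$, then
$$a_j\le d+3w^4N_{j-1}\le4w^{-4}N_j. \tag{7}$$
Lemma 3(a) then gives
$$\mathbb E|P_j|\le w^3N_{j-1}+O(w^2N_j)+512w^2a_j\le w^3N_j.$$
So the claim and (7) hold for all $j$.

**The two inputs share few records.** Fix $j$. Let $D'\in\mathcal G$ be the input encoded by $Z^{(j)}$, and put $X=|\mathcal E_j(D)\cap\mathcal E_j(D')|$.

Let $\alpha$ be the joint law of $(\mathcal E_j(D),\mathcal E_j(D'))$. Let $\beta$ be the product of the law of $\mathcal E_j$ under $\mu$ and the law of $\mathcal E_j(D')$. By (6), the law of $D$ is pointwise at most $2n^2\mu$. Together with Lemma 3(b), this gives
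$$\mathrm{KL}(\alpha\|\beta)\le I(\mathcal E_j(D):\mathcal E_j(D'))+\log(2n^2)\le2a_j+d.$$

Apply (2) to the function $X\ln(1+\theta)$, with $\theta=w^{-2}$. The expectation under $\beta$ is bounded by Lemma 4, because $D'$ satisfies (T3). Using (7), we get
$$\frac\theta2\,\mathbb EX\le2a_j+2d+120\cdot250\,\theta^2N_j=O(w^{-4}N_j).$$
Thus $\mathbb EX=O(w^{-2}N_j)$. By (T2) and (T1),
$$\mathbb E|S(D)\cap S(D')|\le10w\sqrt{L_j}\,\mathbb EX=O(d\sqrt B/w)\le\tfrac14\mathbb E|S(D)|. \tag{8}$$

**Each round costs probes.** Let $T_x$ be the decision tree of the original, unamplified algorithm for the query $(x,\hat x)$. Its coins are independent of everything above. Define
$$m_j=\mathbb E\,\big|\{x\in S(D):T_x(Z)\ne T_x(Z^{(j)})\}\big|,$$
$$h_j=\mathbb E\,\big|\{x\in S(D):T_x\text{ run on }Z\text{ probes }P_j\setminus P_{j-1}\}\big|.$$

If $x\in S(D)\setminus S(D')$, the correct answers on the two inputs differ. Both runs are correct with probability at least $1/3$. So (8) gives $m_j\ge\frac14\mathbb E|S(D)|$. On the other hand, Lemma 3(c) gives $m_j\le h_j+\frac18\mathbb E|S(D)|$. Hence $h_j\ge\frac18\mathbb E|S(D)|$.

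The sets $P_j\setminus P_{j-1}$ are disjoint, and each query makes at most $t$ probes. Therefore $\sum_jh_j\le t\,\mathbb E|S(D)|$. This proves (5) and Theorem 1. ∎

## 5. The upper bound

Notation in this section is independent of Sections 3 and 4. We may assume that $n$ is large.

We store the Dyck path of Section 2, of length $N=2n$. Let $\mathrm{ht}(p)$ be its height after $p$ steps. Let $p_i$ be the position just before the $i$-th up-step, so that $\mathrm{ht}(p_i)=D_i-1$. The rightmost minimum $p$ of $\mathrm{ht}$ on $[p_i,p_j]$ is followed by an up-step. By (1),
$$\mathrm{RMQ}(i,j)=\frac{p+\mathrm{ht}(p)}2+1.$$
It therefore suffices to support two *path operations*:

* find the $k$-th up-step;
* find the position and height of the rightmost minimum in a range.

Let $W=C_0w$ for a large integer constant $C_0$, and put
$$b=\lfloor\sqrt W\rfloor,\qquad\Delta=2^{W/100}.$$
Call a quantity *small* if it is at most $N^{O(1)}W^{O(b)}$, with implied constants independent of $C_0$. Its logarithm is then $O(W/C_0+\sqrt W\log W)$. We choose $C_0$ so that all the small quantities below are at most $\Delta$.

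If $N<W$, we store the index of the input and read all of it. So assume $N\ge W$.

### 5.1 Two encoding tools

The first tool is a mixed-radix form of the technique of Dodis, Pătraşcu and Thorup [DPT10].

**Lemma 6 (packing).** Consider $m$ alphabets, each of size at most $2^{2W}$, and let $X$ be the product of their sizes. For any integer $\beta\ge0$, a tuple of symbols can be encoded by $\beta$ bits together with one number from a set of size
$$\big\lceil(1+2^{-W})^{2m}X/2^\beta\big\rceil.$$
Given this number, any symbol can be decoded with $O(1)$ probes to the bits.

*Proof.* Put $R=2^W$. Greedily merge consecutive symbols into groups whose alphabet sizes $X_j$ lie in $[R^3,R^5)$. This leaves one possibly empty group of size less than $R^3$.

Set $Y_0=1$ and $y_0=0$, and process the full groups in order. Choose the integer $\beta_j$ with $X_j/(2R)<2^{\beta_j}/Y_{j-1}\le X_j/R$. Put
$$A_j=\lfloor2^{\beta_j}/Y_{j-1}\rfloor,\qquad Y_j=\lceil X_j/A_j\rceil.$$
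Then $A_j\ge R$ and $R\le X_j/A_j\le4R$. Write the value of the group as $y_jA_j+a_j$, with $0\le a_j<A_j$ and $0\le y_j<Y_j$. Store $(y_{j-1},a_j)$ in a field of $\beta_j=O(W)$ bits. By construction,
$$2^{\beta_j}Y_j\le(1+1/R)^2\,Y_{j-1}X_j.$$

Form one integer whose low bits are these fields, and whose leading $O(W)$ bits encode the last $y_j$ together with the leftover group. The inequalities telescope, so this integer is less than $(1+1/R)^{2m}X$. Store its low $\beta$ bits, and let the remaining high part be the number. Each symbol is determined by at most two fixed ranges of $O(W)$ bits of the integer. ∎

The second tool is blind trie search [AFK84, FG99].

**Lemma 7 (search index).** A nondecreasing list of at most $b$ integers in $[0,N]$ has an index of $O(b\log W)$ bits with the following property. Given the index and $k\in[0,N]$, one can count the entries less than $k$ by reading one entry.

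*Proof.* Store the shape of the compacted binary trie of the distinct values, the bit position tested at each branching node, and the range of list indices at each leaf. Follow the bits of $k$ at the branching nodes down to a leaf, and read that entry. It has a longest common prefix with $k$ among all entries. Unless it equals $k$, the first differing bit shows where $k$ leaves the trie and on which side. In either case this determines the count. ∎

### 5.2 Codes

The *label* of a word in $\{\pm1\}^\ell$ is the pair $(s,m)$ of its final height and its minimum height, counting the initial height $0$. Its *span* is $h=s-2m$. Note that $h\ge\max(|s|,|m|)$.

Let $s\equiv\ell\pmod2$ and $m\le\min(0,s)$. By the reflection principle, a uniform word has label $(s,m)$ with probability
$$f_\ell(h)=2^{-\ell}\left[\binom{\ell}{\frac{\ell+h}2}-\binom\ell{\frac{\ell+h}2+1}\right]=2^{-\ell}\,\frac{h+1}{\ell+1}\binom{\ell+1}{\frac{\ell+h}2+1}. \tag{9}$$

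A *code of length $\ell\ge W$ and excess $\varepsilon$* consists of:

* a set $K$ of at most $(1+\varepsilon)2^W$ *spills*, each carrying the label of some word of length $\ell$;
* an injection $\{\pm1\}^\ell\to K\times\{0,1\}^{\ell-W}$ that maps each word to a spill carrying its label and a bit string called its *body*.

By injectivity, a label of span $h$ is carried by at least $2^Wf_\ell(h)$ spills.

Suppose a word is split into $c$ consecutive *children*. Let $S_i$ be the height at the end of child $i$, with $S_0=0$. Let $M_i$ be the minimum height in child $i$, including both endpoints. Child $i$ then has label $(S_i-S_{i-1},M_i-S_{i-1})$ and span $S_{i-1}+S_i-2M_i$.

**Lemma 8 (combining codes).** Let $2\le c\le b$. Let $\ell_1,\dots,\ell_c\ge W$ differ by at most one and have sum at most $N$. Suppose we are given codes of these lengths with excess $\varepsilon\in[\Delta^{-8},\Delta^{-2}]$.

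Then there is a code of length $\sum_i\ell_i$ and excess $b^2\varepsilon$, whose body consists of $(c-1)W$ bits followed by the children's bodies. Given its spill, each of the following takes $O(1)$ probes:

1. find the spill of child $i$ and the values $S_{i-1},S_i,M_i$;
2. find the rightmost child minimizing $M_i$ in a given range of children;
3. find the child containing the $k$-th up-step.

We prove Lemma 8 in the next two subsections. Put $\sigma=\sqrt{\min_i\ell_i}$. Let $\rho$ be the largest power of two not exceeding $\max(1,\sigma/(128W))$. Then $\sigma/(256W)\le\rho\le\sigma$, and $\rho>1$ implies $\sigma\ge256W$.

### 5.3 A nonnegative product approximation

The next lemma adapts Yu's method [Yu19] to the joint law of endpoint and minimum. The method approximates by a polynomial and absorbs the negative monomials into the constant term.

**Lemma 9.** Let $\ell$ be one of the $\ell_i$. Let $Q$ be a product of three nonempty sets of integers, each of diameter less than $\rho$. Suppose every $(x,y,m)\in Q$ has $m\le\min(x,y)$ and $y-x\equiv\ell\pmod 2$. Suppose also that some point of $Q$ has $x+y-2m\le\sigma W$.

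Then there is a sum of $O(W^3)$ terms
$$\tilde f(x,y,m)=\sum_\tau a_\tau(x)\,a'_\tau(y)\,a''_\tau(m),$$
whose factors take integer values in $[0,3\cdot2^{W/3}]$, such that on $Q$
$$0\le\tilde f(x,y,m)-2^Wf_\ell(x+y-2m)\le O(W^32^{2W/3}).$$

*Proof.* We first approximate $f_\ell(x+y-2m)$ from above, within $4\cdot8^{-W}$, by a sum of $O(W^3)$ products of nonnegative real factors. If $\rho=1$, then $Q$ is a single point and one term suffices. So assume $\rho>1$.

Let $h_0\in[0,\sigma W]$ be the minimum of $x+y-2m$ on $Q$. We can write
$$x+y-2m=h_0+z,\qquad z=\rho(\xi_1+\xi_2+2\xi_3),$$
where $\xi_1,\xi_2,\xi_3\in[0,1]$ depend only on $x,y,m$ respectively. By (9),
$$f_\ell(h_0+z)=f_\ell(h_0)\Big(1+\frac z{h_0+1}\Big)G(z),\qquad G(z)=\frac{\Gamma(\zeta_1(0))\,\Gamma(\zeta_2(0))}{\Gamma(\zeta_1(z))\,\Gamma(\zeta_2(z))},$$
where $\zeta_1(z)=\frac{\ell-h_0-z}2+1$ and $\zeta_2(z)=\frac{\ell+h_0+z}2+2$.

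Consider complex $z$ with $|z|\le R:=\sigma/(4W)$. Both $\zeta_1$ and $\zeta_2$ have real part at least $\ell/4+1$, and $|\zeta_1-\zeta_2|\le2\sigma W$. On that half-plane, the digamma function $\psi=\Gamma'/\Gamma$ satisfies
$$|\psi'(\zeta)|=\Big|\sum_{k\ge0}(\zeta+k)^{-2}\Big|\le4/\ell.$$
Therefore
$$|G'/G|=\tfrac12|\psi(\zeta_1)-\psi(\zeta_2)|\le4W/\sigma=1/R.$$
Since $G(0)=1$, we have $|G|\le e$ on the disc. By Cauchy's estimate, the $k$-th Taylor coefficient of $G$ has absolute value at most $eR^{-k}$.

Expand $G$ in $\xi_1,\xi_2,\xi_3$. The absolute values of the coefficients of total degree $k$ sum to at most $e(4\rho/R)^k\le e\,8^{-k}$. Over all $k\ge1$ they sum to at most $e/7<1/2$. In particular, $G\ge1/2$ on $Q$. Truncating at degree $W$ and adding $8^{-W}$ gives a polynomial $\tilde G$ with $G\le\tilde G\le G+2\cdot8^{-W}$ on $Q$.

Consider a negative monomial $-\gamma\,\eta_1\eta_2\eta_3$ of $\tilde G$, where $\eta_i$ is a power of $\xi_i$. Take $\gamma$ from the constant term and use
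$$1-\eta_1\eta_2\eta_3=(1-\eta_1)+\eta_1(1-\eta_2)+\eta_1\eta_2(1-\eta_3).$$
After doing this for all negative monomials, the constant term is still positive. So $\tilde G$ is a sum of $O(W^3)$ nonnegative products.

The prefactor $f_\ell(h_0)(1+z/(h_0+1))$ is a sum of four nonnegative products. It equals $f_\ell(h_0+z)/G(z)\le2$ on $Q$. Multiplying it by $\tilde G$ gives the desired real approximation.

Each term of this approximation is at most $2$ on $Q$. Since $Q$ is a product set, we can rescale the three factors of a term so that each is at most $2$. Now multiply every factor by $2^{W/3}$ and round up. This multiplies each term by $2^W$ and then increases it by $O(2^{2W/3})$. ∎

### 5.4 Proof of Lemma 8

#### Regular and exceptional spills

Let $K_i$ be the spill set of child $i$. Number the spills carrying each label $1,2,\dots$, and call this number the *rank* of the spill. A spill is *regular* if its span $h$ is at most $\sigma W$ and its rank is at most $2^Wf_{\ell_i}(h)$. Otherwise it is *exceptional*. Let $\mathrm{reg}_i(\lambda)$ and $\mathrm{exc}_i(\lambda)$ count the two kinds of spills with label $\lambda$.

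The span of a word is at most three times its largest absolute height. By the maximal form of Hoeffding's inequality, a uniform word of length $\ell_i$ has span above $\sigma W$ with probability at most $2e^{-W^2/36}\le2^{-W}$. For spans $h\le\sigma W$, we have $\mathrm{reg}_i(\lambda)=\lfloor2^Wf_{\ell_i}(h)\rfloor$. The number of labels is small. Consequently,
$$2^Wf_{\ell_i}(h)\le\mathrm{reg}_i(\lambda)+1\ \text{ for every }\lambda\text{ of span }h, \tag{10}$$
$$\sum_\lambda\mathrm{exc}_i(\lambda)\le\varepsilon2^W+\Delta\le2\varepsilon2^W. \tag{11}$$
Also, by (9) and the bound $2^{-k}\binom kj\le1/\sqrt k$, a regular spill has rank at most
$$4W2^W/\sigma^2. \tag{12}$$

We will represent each tuple in $K_1\times\dots\times K_c$ by a *header* and at most $3b$ *symbols*, subject to three requirements:

* The header determines the label of the concatenation.
* The header determines the symbols' alphabets, each of size at most $2^{2W}$.
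* Each of operations 1–3 needs only the header and $O(1)$ symbols.

The *weight* of a header is the product of its alphabet sizes. We will bound the number of headers that occur and their total weight.

#### Boxes

For a tuple of spills, let $E$ be the set of exceptional children, and let
$$v=(S_0,\dots,S_c,M_1,\dots,M_c).$$
A *dyadic interval* is a set of integers of the form $[k2^j,(k+1)2^j)$ with $j\ge0$. For each coordinate $\alpha$, define a dyadic interval $I_\alpha$ as follows. If another coordinate has the same value, put $I_\alpha=\{v_\alpha\}$. Otherwise let $I_\alpha$ be the largest dyadic interval of length at most $\rho$ that contains $v_\alpha$ and the value of no other coordinate. The *box* of $v$ is $\prod_\alpha I_\alpha$.

Dyadic intervals are nested or disjoint. Hence any two of the $I_\alpha$ are disjoint or are the same singleton. All vectors in the box therefore have the same order pattern, including ties.

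They also all have the same box. Indeed, if $|I_\alpha|<\rho$, the dyadic parent of $I_\alpha$ contains the value $v_\beta$ of another coordinate. It then contains all of $I_\beta$, so $I_\alpha$ cannot be enlarged for any vector of the box. Thus distinct boxes are disjoint.

Define the *crowding* of $v$ by
$$\chi(v)=\prod_\alpha\frac{\rho}{|I_\alpha|}.$$
We use one of two formats, depending on $|E|$ and $\chi(v)$.

#### Main format: $|E|\le1$ and $\chi(v)\le\Delta^{40}$

Shrink the box of $v$ in two ways. First, restrict each $S_i$ to the parity of $\ell_1+\dots+\ell_i$. Second, *pin* the following coordinates to their actual values:

* $S_0$ and $S_c$;
* the first of the smallest $M_i$;
* $S_{i-1},S_i,M_i$ for $i\in E$.

Call the result the *pinned box*. It is a product set. Which coordinates are pinned depends only on $E$ and the order pattern. So for fixed $E$, distinct pinned boxes are disjoint.

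For each $i\notin E$, the projection of the pinned box to $(S_{i-1},S_i,M_i)$ satisfies the hypotheses of Lemma 9, because the order pattern is constant. Fix the resulting function $\tilde f_i$ for this box.

The rank of child $i$'s spill is at most $\tilde f_i(S_{i-1},S_i,M_i)$. Given these three coordinates, we can therefore represent the rank injectively by a term index $\tau_i$ and three *digits*. The digits range over sets of sizes $a_{\tau_i}(S_{i-1})$, $a'_{\tau_i}(S_i)$ and $a''_{\tau_i}(M_i)$. Attach each digit to the coordinate that determines its range.

The header consists of $E$, the pinned box, and the indices $\tau_i$. Each coordinate has one symbol, consisting of its value and its at most two attached digits. The alphabet of this symbol is the set of all such tuples allowed by the header. If $i\in E$, one more symbol identifies child $i$'s spill among the exceptional spills with the pinned label.

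*Operations.* The header gives the label of the concatenation, and it answers operation 2. Operation 1 reads at most three symbols.

For operation 3, let $U_i=(\ell_1+\dots+\ell_i+S_i)/2$ be the number of up-steps in the first $i$ children. We must compare $k$ with all the $U_i$. If $\rho=1$, the header determines them. Otherwise it decides every comparison with $|U_i-k|>\rho$. In that case a regular child has at least $(\sigma^2-\sigma W)/2>2\rho$ up-steps. Since $|E|\le1$, we get $U_{i+2}-U_i>2\rho$. So at most two comparisons remain, and each needs one symbol.

*Number of headers.* The following data determine the header.

* The set $E$, the pinned coordinates and their values, the lengths $|I_\alpha|$, and the indices $\tau_i$. The number of choices is small.
* The values $\lfloor v_\alpha/\rho\rfloor$. For a regular child, $S_i$ and $M_i$ lie within $\sigma W\le256W^2\rho$ of $S_{i-1}$. For an exceptional child they are pinned. Going from left to right, there are $W^{O(b)}$ choices.
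* The position of each $I_\alpha$ inside its dyadic interval of length $\rho$. There are $\chi(v)\le\Delta^{40}$ choices.

So there are at most $\Delta^{41}$ headers.

*Total weight.* Fix $E$ and a pinned box, and sum the weights over all choices of term indices. By distributivity, the sum equals
$$\sum_{v\text{ in the pinned box}}\ \prod_{i\notin E}\tilde f_i(S_{i-1},S_i,M_i)\ \prod_{i\in E}\mathrm{exc}_i(\lambda_i),$$
where $\lambda_i=(S_i-S_{i-1},M_i-S_{i-1})$. By Lemma 9 and (10), $\tilde f_i\le\mathrm{reg}_i(\lambda_i)+O(W^32^{2W/3})$.

For fixed $E$, the pinned boxes are disjoint. The map $v\mapsto(\lambda_1,\dots,\lambda_c)$ is injective because $S_0=0$. Each $\lambda_i$ lies in $[-3N,3N]^2$, which has a small number of integer points. Summing over boxes and then over $E$, the total weight is at most
$$\prod_{i=1}^c\big(|K_i|+\Delta2^{2W/3}\big)\le(1+2\varepsilon)^b\,2^{cW}. \tag{13}$$

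#### Fallback format: all other tuples

The header contains $E$, the label of the concatenation, the order pattern of the $M_i$, and the index of Lemma 7 for $U_1,\dots,U_c$.

For each $i\in E$, one symbol stores the exceptional spill together with $S_{i-1}$. By (11), its alphabet has size at most $6N\varepsilon2^W$. Note that $6N\varepsilon\le1$.

For each $i\notin E$, call the coordinates $S_i$ and $M_i$ *free*. Let $a$ be the last exceptional child before $i$, or $a=0$ if there is none. Three symbols store the rank of the spill and the offsets $S_i-S_a$ and $M_i-S_a$. Each offset lies in $[-b\sigma W,b\sigma W]$, so its alphabet has size at most $3b\sigma W$. By (12), the three alphabet sizes have product at most $36b^2W^32^W$.

The weight of a header is therefore at most
$$W^{O(b)}(6N\varepsilon)^{|E|}\,2^{cW}. \tag{14}$$
If $|E|\ge2$, this completes the format.

Now suppose $|E|\le1$, so that $\chi(v)>\Delta^{40}$. Here we save space on near-ties. Sort the $2c+1$ coordinates by value. For each adjacent pair $\kappa$ in this order, let $g_\kappa\ge1$ be the least power of two exceeding the difference of the two values. Put $\gamma_\kappa=\max(1,\rho/g_\kappa)$.

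If $|I_\alpha|<\rho$, some other coordinate is at distance less than $2|I_\alpha|$ from $v_\alpha$. Then $\rho/|I_\alpha|\le2\gamma_\kappa$ for some adjacent pair $\kappa$ containing $\alpha$. Hence
$$\chi(v)\le2^{2c+1}\prod_\kappa\gamma_\kappa^2.$$
The adjacent pairs split into two matchings. For one of them, $\prod_\kappa\gamma_\kappa\ge(\chi(v)/2^{2c+1})^{1/4}$. From this matching, delete the pairs with $\gamma_\kappa=1$, and the at most three pairs that contain a non-free coordinate. Since $\gamma_\kappa\le N$, the remaining matching satisfies
$$\prod_\kappa\gamma_\kappa\ge\frac{\Delta^{10}}{2^cN^3}\ge\Delta^9.$$

Add these ordered pairs and their numbers $g_\kappa$ to the header. In each pair, replace the offset of the later coordinate in the sorted order by its difference from the earlier one. That alphabet now has size $g_\kappa=\rho/\gamma_\kappa\le3b\sigma W/\gamma_\kappa$. The bound (14) therefore improves by a factor of $\Delta^9$.

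*Operations.* Any coordinate is recovered from at most three symbols: a difference, an offset, and the symbol of an exceptional child. This gives operation 1. The header answers operation 2, and Lemma 7 gives operation 3.

*Headers and weight.* The number of fallback headers is small. By (14) and the saving above, their total weight is at most
$$\Delta(\varepsilon^2+\Delta^{-9})\,2^{cW}\le2\varepsilon\,2^{cW}. \tag{15}$$

#### The new code

For each header, pack its symbols by Lemma 6 with $\beta=(c-1)W$. The new spill is the header together with the number produced by that lemma. The new body is the $\beta$ packed bits followed by the children's bodies, so it has length $\sum_i\ell_i-W$.

This encoding is injective, since operation 1 recovers every child's spill. Operations 1–3 take $O(1)$ probes. There are at most $\Delta^{42}$ headers, and rounding adds at most one spill per header. By (13) and (15), the number of spills is at most
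$$(1+2^{-W})^{6b}\big((1+2\varepsilon)^b+2\varepsilon\big)2^W+\Delta^{42}=(1+O(b\varepsilon))2^W\le(1+b^2\varepsilon)2^W.$$
This proves Lemma 8. ∎

### 5.5 The full data structure

**Lemma 10.** For $W\le\ell\le N$, there is a code of length $\ell$ and excess $\Delta^{-7}$ for which, given the spill, both path operations take $O(1+\log\ell/\log w)$ probes.

*Proof.* We build a tree. A word of length $\ell<2W$ is a leaf. Give each of its possible labels, of span $h$, exactly $\lceil2^Wf_\ell(h)\rceil$ spills. This is enough for an injection, and the excess is at most $\Delta2^{-W}\le\Delta^{-8}$. A leaf is decoded completely with $O(1)$ probes.

Split a longer word as evenly as possible into $c=\min(b,\lfloor\ell/W\rfloor)$ children. Encode them recursively and apply Lemma 8. If $c<b$, all the children are leaves. So the tree has height at most $1+\log_b\ell$.

By induction, a node of height $k$ has excess $b^{2k}\Delta^{-8}\le b^2N^2\Delta^{-8}\le\Delta^{-7}$. Thus Lemma 8 applies at every node. The shape of the tree and the addresses of all bodies depend only on $\ell$.

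To find an up-step, descend using operations 3 and 1.

To find a range minimum, first descend to the two ends of the range using operation 1, keeping track of absolute heights. The range splits into at most two parts of leaves and $O(1+\log_b\ell)$ runs of consecutive siblings, whose parents lie on the two paths. Operations 2 and 1 give the minimum height of each run and its rightmost minimizing child. Choose the rightmost candidate of least height. If it is a whole node, descend into it using operations 2 and 1.

Each operation spends $O(1)$ probes per level, and $\log b=\Theta(\log w)$. ∎

**Proof of Theorem 2.** Let $C_1$ be a sufficiently large constant.

*Case 1: $r<C_1W$.* Encode the whole path by Lemma 10. The Dyck paths are exactly the words with label $(0,0)$. This label has probability $p=C_n/4^n\ge n^{-2}\ge\Delta^{-7}$. The other labels are carried by at least $(1-p)2^W$ spills. So at most $(p+\Delta^{-7})2^W\le2p2^W$ spills carry $(0,0)$.

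Store the index of the spill among these, followed by the body. This takes at most
$$\lceil\log(2p2^W)\rceil+N-W=\lceil\log C_n\rceil+1$$
bits. The query time is $O(1+\log n/\log w)$. Since $r=O(w)$, this is $O(1+\log(n/r)/\log w)$.

*Case 2: $r\ge C_1W$.* Split the path as evenly as possible into $d=\lfloor r/(C_1W)\rfloor$ pieces. Each has length at least $W$ and at most $O(nW/r)$. Encode each piece by Lemma 10. Besides the bodies, store the following.

* For each piece, store its spill, its starting height and its minimum height.
* Store a constant-time RMQ structure of $O(d)$ words [GBT84, HT84] on the minima of the pieces, breaking ties to the right.
* Store a search structure for the cumulative up-step counts of the pieces. Split $[0,n]$ into $O(d)$ buckets of width $\lceil n/d\rceil$. Each bucket stores the number of smaller counts and a static $b$-ary search tree on its distinct counts and their ranks, with the index of Lemma 7 at each node. This takes $O(d)$ words in total. It finds the piece containing a given up-step with $O(1+\log_b(n/d))$ probes.

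The total space is $N+O(dW)$ bits. Since $N\le\log C_n+2\log n$, this is at most $\log C_n+r$ when $C_1$ is large enough.

Each path operation uses these auxiliary structures and $O(1)$ operations inside pieces. It therefore takes
$$O\Big(1+\frac{\log(nW/r)}{\log w}\Big)=O\Big(1+\frac{\log(n/r)}{\log w}\Big)$$
probes. ∎
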